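\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fR}{\mathfrak R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cS}{\mathscr S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\bw}{\bar\omega}
\newcommand{\be}{\bar\eta}
\newcommand{\ot}{\otimes}
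\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Rep}{Rep}

\begin{document}

\title[The Unicity Theorem and the center of the $\SL_n$-skein algebra]{The Unicity Theorem and the center of the $\SL_n$-skein algebra of a closed or punctured surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $\SL_n$-skein algebra of an oriented surface of finite type, closed or punctured, for every $n$ and at every root of unity. We prove that it is a domain and a finite module over its center, so that the Unicity Theorem holds for its representations. The center is normal, and is generated by the peripheral skeins and an explicit part of the image of the Frobenius map. We compute the rank over the center. This extends the theorems of Kim and Wang on $\SL_3$ and punctured surfaces, proves their conjectures on the center and rank for closed surfaces, with a corrected formula for the torus, and settles a conjecture of Bonahon and Higgins.
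\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $n\ge2$ and $\bar q\in\C^\times$, and put $q=\bar q^{\,n}$. An {\bf $\SL_n$-web} in an oriented $3$-manifold is a framed oriented trivalent graph whose edges are colored by exterior powers of the standard representation $V$. Throughout, $\fS$ is a connected oriented surface of genus $g$ with $p\ge0$ punctures, and $\overline\fS$ is the closed surface obtained by filling them. The {\bf $\SL_n$-skein algebra} $\cS_{\bar q}(\fS)$ is spanned over $\C$ by the webs in $\fS\times[-1,1]$, modulo the relations of Cautis, Kamnitzer and Morrison \cite{CKM}, and its product is stacking. Up to sign conventions, this is the algebra studied by Bonahon and Higgins \cite{BH}. It is the Kauffman bracket skein algebra for $n=2$, the algebra of \cite{KW} for $n=3$, and Sikora's algebra \cite{Sik,LS} whenever $[n]_q!\ne0$. It deforms the ring $\cO(\fX)=\cO(\fR)^{\SL_n}$, where $\fR=\Hom(\pi_1\fS,\SL_n(\C))$ and $\fX$ is the character variety.

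For $n=2$, Frohman, Kania-Bartoszynska and L\^e \cite{FKL1,FKL2} found the center and the rank at all roots of unity, and proved the Unicity Theorem. Kim and Wang \cite{KW} did the same for $n=3$ and $p>0$. Both works rest on a basis of diagrams with good coordinates. Kim and Wang left open the closed surfaces and the case $n\ge4$. We treat both, without using such a basis.

Let $\bw$ be any root of unity, and set
\[
N'={\rm ord}(\bw^2),\qquad d=\gcd(N',n),\qquad N=N'/d,\qquad \be=\bw^{N^2}.
\]
Then $\omega=\bw^n$ satisfies ${\rm ord}(\omega^2)=N$, and $\eta=\be^n=\pm1$. An algebra is {\bf affine almost Azumaya} if it is a finitely generated domain which is a finite module over its center.

\begin{theorem}\label{main1}
For all $n$, $g$, $p$ and $\bw$, the algebra $\cS_{\bw}(\fS)$ is affine almost Azumaya.
\end{theorem}

Let $Z$ be the center of $\cS_{\bw}(\fS)$. The {\bf rank} of the skein algebra is $K=\dim_{\Frac Z}(\cS_{\bw}(\fS)\ot_Z\Frac Z)$.

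\begin{theorem}[Unicity Theorem]\label{main2}
Every irreducible representation of $\cS_{\bw}(\fS)$ has dimension at most $K^{1/2}$, and every point of ${\rm MaxSpec}(Z)$ is the central character of one. For each point of a Zariski open dense subset, this representation is unique and has dimension $K^{1/2}$, and all representations with that central character are semisimple.
\end{theorem}

The skein algebra is graded by $H=H_1(\overline\fS;\Z/n)$. A superscript $(d)$ will denote the sum of the components with degree in $dH$. There is a Frobenius map $\cF:\cS_{\be}(\fS)\to\cS_{\bw}(\fS)$, given on links by threading (Proposition \ref{frob}). A {\bf peripheral skein} is a colored loop around a puncture.

\begin{theorem}[center]\label{main3}
The map $\cF$ is injective. The center $Z$ is a normal domain, generated by the peripheral skeins and $\cF(\cS_{\be}(\fS)^{(d)})$. In particular, $Z\cong\cO(\fX)^{(d)}$ if $\fS$ is closed.
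\end{theorem}

\begin{theorem}[rank]\label{main4}
If $2g-2+p>0$, then
\[
K=d^{2g}\,N^{(2g-2+p)(n^2-1)-p(n-1)}.
\]
For the closed torus, $K=d^2N^{2(n-1)}$. For a sphere with at most two punctures, $K=1$.
\end{theorem}

For $n=3$ and $p=0$, these are the statements on the center and rank conjectured in \cite[\S\S7--8]{KW}, except that the rank formula proposed there must be changed for the torus. Bonahon and Higgins \cite[Conjecture 16]{BH} predicted that $Z$ is generated by the peripheral skeins and the links threaded by the $N'$-th power elementary polynomials.

\begin{corollary}\label{main5}
The Bonahon--Higgins conjecture holds if $d=1$. It fails if $d>1$, $n\ge3$ and $g\ge1$.
\end{corollary}

We now describe the closest earlier work. Kim, L\^e and Wang \cite{KLW} constructed the Frobenius map for stated $\SL_n$-skein algebras, proved the threading formula when $[n]_\omega!\ne0$, and obtained a Frobenius map for a quotient of the skein algebra of a surface without boundary. Karuo and Wang \cite{KaW} computed centers and ranks of stated skein algebras of surfaces with boundary. Baseilhac, Faitg and Roche \cite{BFR} did so at odd roots of unity for graph algebras and their invariants under the small quantum group. These are larger algebras than $\cS_{\bw}(\fS)$, whose study they announce. Ganev, Jordan and Safronov \cite{GaJS} proved that quantum character varieties of closed surfaces are generically Azumaya, under restrictions on the root of unity. They work with a quantum Hamiltonian reduction, and Proposition \ref{tf} identifies the skein algebra with such a reduction when $g\ge2$. Wang \cite{Wa25} computed the center of the balanced Fock--Goncharov algebra; we include a short proof of the version we need. Sun and Wang \cite{SW} gave coordinates for $\SL_3$-webs on closed surfaces, which we do not use.

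Here is an outline of the proof. Good filtrations identify the skein algebra of a punctured surface with an algebra of invariants, and this gives finiteness and an upper bound for the rank. The quantum trace of L\^e and Yu \cite{LY} gives the matching lower bound. Along the way we show that this trace is injective for all punctured surfaces. For a closed surface of genus at least two, we first show that the skein algebra is torsion-free over the Frobenius center. We then localize along a separating curve, and find a grading by the root lattice, a quantum analog of the twist flow. It exhibits the localization as a crossed product over a division algebra. The torus needs a separate argument.

Three questions are not addressed. We do not determine the open set in Theorem \ref{main2}. We do not treat closed surfaces of genus at least two away from roots of unity. For $n\ge4$ and $[n]_\omega!=0$, we make no claim about Sikora's presentation, which uses only the color $V$.

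\section{The $\SL_n$-skein theory}

Put $G=\SL_n(\C)$, $r=n-1$ and $D=n^2-1$. Let $T$ be the diagonal torus, $W$ the Weyl group, $P\supset Q$ the weight and root lattices, and $\rho$ the half-sum of the positive roots. The {\bf degree} of a weight is its class in $P/Q=\Z/n$. We write $q^{(\mu,\nu)}=\bar q^{\,n(\mu,\nu)}$, and fix a total order $\preceq$ on dominant weights which refines the value of $(\lambda,\rho)$. In this section $\bar q$ is arbitrary.

\subsection{Webs and good filtrations}

Let $U$ be Lusztig's form of the quantum group at $q$. By a module we mean a comodule over $\cO_q=\cO_q(\SL_n)$. The finite-dimensional modules form a ribbon category $\cC_{\bar q}$, whose pivotal element acts on weight $\nu$ by $(-q)^{(2\rho,\nu)}$, as in \cite{LS}. The $R$-matrix is triangular in the following sense.
\begin{itemize}
\item[(R)] At a crossing of sign $\pm$, weight vectors of weights $\mu$ (over) and $\nu$ (under) are multiplied by $q^{\pm(\mu,\nu)}$, up to terms of weights $\mu+\beta$ and $\nu-\beta$ with $\beta>0$.
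\end{itemize}
Let $\cW$ be the full subcategory of tensor products of the modules $\Lambda^kV$. For every $\bar q$ it is presented by webs \cite{CKM,El}. So $\cS_{\bar q}(\fS)$ is the skein algebra of ribbon graphs colored by $\cW$. Each object of $\cW$ is isomorphic to some $E_\lambda=\bigotimes_k(\Lambda^kV)^{\ot a_k}$, where $\lambda=\sum a_k\varpi_k$.

Let $\Delta(\lambda)$ and $\nabla(\lambda)$ be the Weyl and dual Weyl modules. A module is {\bf good} if it has an ascending filtration with dual Weyl quotients. Let $B=\int^{E}E^*\ot E$ be $\cO_q$ with the adjoint action. The following facts hold for all $q$ \cite{Don}.
\begin{itemize}
\item[(G1)] Tensor products of good modules are good. If $X$ is good, then $H^i(U,X)=0$ for $i>0$, and $\dim X^U$ is the number of trivial quotients in a good filtration.
\item[(G2)] There is a surjection $E_\lambda\to\nabla(\lambda)$ with good kernel, and dually an inclusion $\Delta(\lambda)\subset E_\lambda$.
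\item[(G3)] The matrix coefficients of the modules with all dominant weights $\preceq\lambda$ span a submodule $B_{\preceq\lambda}$. The map from $E_\lambda^*\ot E_\lambda$ induces $\Delta(\lambda)^*\ot\nabla(\lambda)\cong B_{\preceq\lambda}/B_{\prec\lambda}$.
\end{itemize}

\begin{lemma}\label{coend}
If $X$ is good, then $\int^{E\in\cW}(X\ot E^*\ot E)^U\to(X\ot B)^U$ is bijective.
\end{lemma}

\begin{proof}
By (G1), (G2) and induction on the length, a finite-dimensional good module is a quotient, with good kernel, of the sum of the $E_\mu$ indexed by its filtration. Apply this to the kernels of $E_\lambda\to\nabla(\lambda)$ and $E_\lambda^*\to\Delta(\lambda)^*$. We get maps $E'\to E_\lambda\to E''$, where $E'$ and $E''$ are sums of $E_\mu$ with $\mu\prec\lambda$, and an exact sequence
\[
(E''^*\ot E_\lambda)\oplus(E_\lambda^*\ot E')\to E_\lambda^*\ot E_\lambda\to\Delta(\lambda)^*\ot\nabla(\lambda)\to0
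\]
in which both kernels are good. It stays exact under $(X\ot-)^U$. Filter the coend by $\lambda$. By the coend relation, elements from the first term have lower filtration. So the $\lambda$-th layer is a quotient of $(X\ot\Delta(\lambda)^*\ot\nabla(\lambda))^U$. By (G1) and (G3), this space is exactly the $\lambda$-th layer of $(X\ot B)^U$.
\end{proof}

\subsection{Skein algebras as invariants}

Suppose $p>0$. View $\fS$ as a disc with $m=2g+p-1$ bands, and mark an interval on its boundary. The {\bf stated skein algebra} $A=A_{\bar q}$ is spanned by $\cC_{\bar q}$-colored graphs which may end on this interval, with a vector attached to each end. We recall its structure from \cite{BBJ,Co,GuJS,LS}. It is an algebra in the category of modules. Cutting the bands gives $A\cong B^{\ot m}$, and the product is that of $\cO_q^{\ot m}$, preceded by crossings between the ends of the two factors. Cutting also identifies the skein module of webs with ends colored by $Y\in\cW$ with
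\begin{equation}\label{cut}
\int^{E_1,\dots,E_m\in\cW}(Y\ot E_1^*\ot E_1\ot\cdots\ot E_m^*\ot E_m)^U.
\end{equation}
The algebra $A$ is a domain \cite[\S6]{LY}. For the annulus, $A=B$. A collar of the marked boundary component gives an algebra map $\mu:B\to A$. Filling the annulus gives the counit $\epsilon:B\to\C$, whose kernel we call $\fm$.

\begin{proposition}\label{inv}
\begin{enumerate}
\item[(a)] If $p>0$, then $\cS_{\bar q}(\fS)=A^U$. In particular, it is a domain.
\item[(b)] If $\fS$ is closed and $A$ is the stated skein algebra of $\fS$ minus a disc, then $\cS_{\bar q}(\fS)$ is the cokernel of the map $(A\ot\fm)^U\to A^U$, $a\ot b\mapsto a\mu(b)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Applying Lemma \ref{coend} $m$ times identifies \eqref{cut} with $(Y\ot A)^U$. This proves (a). Filling the disc imposes the relations that slide an edge across it. Drag such an edge, of color $E$, to the marked interval and cut it. This gives an element $\sum a\ot b$ of $(A\ot E^*\ot E)^U$, and the two sides of the relation are $\sum a\mu(b)$ and $\sum a\epsilon(b)$. By \eqref{cut}, every element of this space gives a combination of such relations. By Lemma \ref{coend}, these elements span $(A\ot B)^U$.
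\end{proof}

\subsection{The skein category of the annulus}

Let $\cA$ have the same objects as $\cW$, with morphisms the webs in the thickened annulus running from one boundary circle to the other. Thus
\[
\cA(Y,Y')=\int^{E\in\cW}\Hom_U(E\ot Y,Y'\ot E).
\]
Write $\Hom_P$ for weight-preserving linear maps. For $\phi:E\ot Y\to Y'\ot E$, choose a weight basis $(b_i)$ of $E$ and put
\[
\chi(\phi)=\sum_i e^{{\rm wt}(b_i)}\,(1\ot b_i^*)\,\phi(b_i\ot-)\ \in\ \Hom_P(Y,Y')\ot\C[P].
\]
This is the generalized character of Etingof and Kirillov \cite{EK}. It respects the coend relation and composition. It identifies the skein algebra of the annulus with $C=\C[P]^W$, by Lemma \ref{coend}.

Put $\tau_\nu(e^\mu)=q^{(\mu,\nu)}e^\mu$. For $f\in C$, the core loop colored by $f$ may pass over or under $Y$. By (R), $\chi$ of these morphisms acts on the weight space $Y_\nu$ by $\tau_\nu f$ and $\tau_{-\nu}f$ respectively. Let $C$ act on $\cA$ by loops passing under, and let $\chi'$ be $\tau_\nu\circ\chi$ on $Y_\nu$. Then $\chi'$ is $C$-linear. Put $L=\Frac\C[P]$.

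\begin{lemma}\label{ann}
The functor $\chi$ is faithful, and $\chi'$ induces isomorphisms
\[
\cA(Y,Y')\ot_CL\cong\Hom_P(Y,Y')\ot L.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{coend}, $\cA(Y,Y')$ is filtered with layers $\Hom_U(\Delta(\lambda)\ot Y,Y'\ot\nabla(\lambda))$. On this layer, the coefficient of $e^\lambda$ in $\chi(\phi)$ is $(1\ot v_\lambda^*)\phi(v_\lambda\ot-)$. Suppose it vanishes. The space $v_\lambda\ot Y$ generates $\Delta(\lambda)\ot Y$ over the negative Borel subalgebra, so $(1\ot v_\lambda^*)\phi=0$. Then $\phi=0$ by Frobenius reciprocity. Hence $\chi$ is faithful, and every layer has dimension at most $s=\dim\Hom_P(Y,Y')$. Comparing growth with that of $C$, whose layers have dimension one, we see that $\cA(Y,Y')$ has rank at most $s$ over $C$.

For $\lambda$ far from the walls, $\Delta(\lambda)\ot Y$ has a Weyl filtration with $\dim Y_\nu$ copies of $\Delta(\lambda+\nu)$, and dually for $Y'\ot\nabla(\lambda)$. So this layer has dimension exactly $s$. We obtain $s$ morphisms whose leading coefficients form a basis of $\Hom_P(Y,Y')$. Their images under $\chi'$ are independent over $L$.
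\end{proof}

\section{The Frobenius map}

\subsection{On the case $q=\pm1$}

The next lemma follows an idea of March\'e \cite{Ma}; see also \cite{Wa24}.

\begin{lemma}\label{twist}
There are a bilinear form $\ell$ on $H$ and a graded linear isomorphism $\cS_{\be}(\fS)\cong\cO(\fX)$, under which the product of elements of degrees $a,b$ is $\be^{2\ell(a,b)}$ times the product of functions. A link goes to a nonzero multiple of its trace function. In particular, $\cS_{\be}(\fS)^{(d)}\cong\cO(\fX)^{(d)}$ as algebras.

The degree zero part of $\cC_{\be}$ is $\Rep\PGL_n$. In this category $A_{\be}$ is the corresponding twist of $\cO(G^m)$. If $p=1$, then $\mu(\fm)$ generates the ideal of the representation scheme of $\overline\fS$.
\end{lemma}

\begin{proof}
The category $\cC_{\be}$ is semisimple, with the fusion rules of $G$. Its braiding on $V\ot V$ is $\kappa=\eta\be^{-1}$ times an involution whose $(-1)$-eigenspace is $\Lambda^2V$. We have $\kappa^{2n}=\kappa^{n^2}=1$. So there is a pointed ribbon category $\cP$, with simple objects $\Z/n$, whose generator has self-braiding $\kappa$ and the same twist as $V$. Tensor the objects of degree $k$ with the object $k$ of the reverse of $\cP$. The resulting category is symmetric with trivial twist, and is generated by an object $V$ with $\Lambda^nV=1$. It is Tannakian \cite{De}, and equals $\Rep G$ because of its fusion rules.

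Thus a graph colored by homogeneous objects of $\cC_{\be}$ is a pair $(\Gamma,\Gamma')$, colored by $\Rep G$ and by $\cP$. Embed $\overline\fS\times[-1,1]$ in $\mathbb R^3$, and send the pair to $\langle\Gamma'\rangle\Gamma$, where $\langle\Gamma'\rangle$ is the evaluation in $\mathbb R^3$. This respects the local relations, and the reverse of $\cP$ gives an inverse map. Stacking multiplies the evaluations, with an extra factor $\kappa^2=\be^{-2}$ for each unit of linking number. So we may take $-\ell$ to be the Seifert form. The same construction applies to $A$, because the ends of its graphs have total degree zero. It respects slides across a disc of $\overline\fS$. For $\Rep G$ itself, Proposition \ref{inv} gives $\cO(\fX)$. Finally, $\be^{2d}=1$.
\end{proof}

For a peripheral or separating curve, this identification may change the trace in $\Lambda^kV$ by $(-1)^k$. This is an automorphism of $C$, and we suppress it.

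\subsection{The Frobenius map and finiteness}

The Hopf algebra embedding $\cO_\eta\to\cO_\omega$, $u_{ij}\mapsto u_{ij}^N$ (see \cite{KLW} for all roots of unity) gives a monoidal functor $\Fr:\cC_{\be}\to\cC_{\bw}$. It multiplies weights by $N$. The quasi-$R$-matrix involves only powers of root vectors below $N$, and the positive ones act by zero on $\Fr E$. Therefore
\begin{equation}\label{diag}
\text{at a crossing with a strand }\Fr E,\text{ only the first term in (R) occurs.}
\end{equation}
Since also $(-\omega)^N=-\eta$, the functor $\Fr$ is ribbon. It induces an algebra embedding $\cF:\Fr(A_{\be})\to A_{\bw}$, compatible with $\mu$ and $\epsilon$.

Let $e_k\in C$ be the character of $\Lambda^kV$. The function $e_k(z^N)$ on $T$ is a polynomial in $e_1,\dots,e_r$. {\bf Threading} it along a knot means replacing each monomial by the corresponding colored parallel copies.

\begin{proposition}\label{frob}
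For every $\fS$ there is an algebra map $\cF:\cS_{\be}(\fS)\to\cS_{\bw}(\fS)$ which threads each link component of color $\Lambda^kV$ by $e_k(z^N)$. It is injective if $p>0$. There is a primitive $d$-th root of unity $\zeta$ with
\begin{equation}\label{comm}
\cF(a)\,x=\zeta^{a\cdot x}\,x\,\cF(a)
\end{equation}
for homogeneous $a$ and $x$, where $a\cdot x$ is the intersection number of their degrees. Hence $Z_0=\cF(\cS_{\be}(\fS)^{(d)})$ is central.
\end{proposition}

\begin{proof}
The map comes from the map on $A$, by Proposition \ref{inv}. The value in $A$ of a knot colored by $E$ is a partial trace of a natural operator. It is additive in exact sequences, so it depends only on the character of $E$. This gives the threading formula. By \eqref{diag}, changing a crossing between $\Fr E$ and $E'$ costs $\bw^{\pm2N\deg E\deg E'}$, and $\bw^{2N}$ has order $d$.
\end{proof}

We need a version of \eqref{comm} in $A$, where an extra factor $\omega^{(\alpha,\beta)}$ comes from the ends. All weights of $A$ lie in $Q$. Choose an integral bilinear form $\theta$ on $Q$ with $\theta(\alpha,\beta)+\theta(\beta,\alpha)=(\alpha,\beta)$, and twist the tensor structure of the forgetful functor by $\omega^{-\theta}$. {\em From now on, $A_{\bw}$ and $B$ have the resulting ring structures.} This does not affect invariants. The extra factor becomes $\omega^{2\theta(\beta,\alpha)}$, which is $1$ for $\alpha\in NQ$. So the braiding with a Frobenius object is now the flip, and \eqref{comm} holds in $A_{\bw}$. Let $\cO_0$ be the image under $\cF$ of the part of $A_{\be}$ with zero class in $H_1(\fS;\Z/n)$. It is central, and $\cO_0\cong\cO(\PGL_n^m)$ by Lemma \ref{twist}.

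\begin{proposition}\label{fin}
The algebra $A_{\bw}$ is a finite projective $\cO_0$-module. For every $\fS$, the algebra $\cS_{\bw}(\fS)$ is a finite $Z_0$-module and a finitely generated algebra.
\end{proposition}

\begin{proof}
The ordered monomials with exponents below $N$ form a basis of the quantum matrix algebra $\cO_\omega(M_n)$ over $\cO_\eta(M_n)$, and $\det_\eta$ maps to $\det_\omega^N$. So $\cO_\omega(M_n)/(\det^N-1)$ is free over $\cO_\eta$, and its summand $\cO_\omega$ is projective. By \eqref{diag}, the $\cF(A_{\be})$-module $A_{\bw}$ is a twist of the $\cO_\eta^{\ot m}$-module $\cO_\omega^{\ot m}$ by a bicharacter of the weight gradings. Hence it is finite projective. As an $\cO_0$-module, $\cF(A_{\be})$ is $\cO(G^m)$, which is finite projective too.

The sum of all submodules of $A_{\bw}$ lying in $\Fr(\Rep\PGL_n)$ is an $\cO_0$-submodule. It is therefore a finite $\PGL_n$-equivariant $\cO_0$-module. By Hilbert's theorem, its space of invariants $A^U$ is finite over the finitely generated algebra $\cO_0^{\PGL_n}\subset Z_0$. The closed case follows by passing to a quotient.
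\end{proof}

\section{The center and the rank for punctured surfaces}

In this section $p>0$ and $2g-2+p>0$. Put $\delta=(2g-2+p)D=\dim\fX$.

\subsection{The balanced lattice}

Choose an ideal triangulation without self-folded triangles, and cut each face into $n^2$ small triangles. The small vertices other than the punctures form a set $\mathcal V$ of size $\delta$. Extend functions on $\mathcal V$ by zero at the punctures. The {\bf balanced lattice} $\Lambda\subset\Z^{\mathcal V}$ consists of the functions which are, on each face, congruent modulo $n$ to an integral combination of the three barycentric coordinates.

Let $\varepsilon$ be the signed adjacency matrix of the Fock--Goncharov quiver. Thus $(a\varepsilon)_v$ is the alternating sum of $a$ over the six neighbors of $v$, or over the four neighbors off the edge if $v$ lies on an edge. Put $\langle a,b\rangle=\frac1n a\varepsilon b^T$.

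\begin{lemma}\label{rhomb}
We have $\Lambda\varepsilon\subset n\Z^{\mathcal V}$. The kernel $\Lambda^\circ$ of $\varepsilon$ in $\Lambda$ is a direct summand of rank $pr$. For $a\in\Lambda$, we have $a\varepsilon\equiv0\pmod{nN}$ if and only if $a\in\Lambda^\circ+N\Lambda$.
\end{lemma}

\begin{proof}
Two adjacent small triangles in a face form a rhombus. Its {\em number} is the sum of $a/n$ at the obtuse vertices minus the sum at the acute ones. These numbers vanish in $\mathbb Q$, or in $\mathbb Q/\Z$, exactly when $a/n$ is affine on each face with values in that group. Since $a$ is zero at the corners, a rational function $a$ on $\mathcal V$ is determined by its rhombus numbers, and lies in $\Lambda$ exactly when they are integers.

The long diagonal of each rhombus points to a corner. Fix a puncture $x$ and $1\le s\le r$. The rhombi pointing to $x$ whose short diagonal has distance $s$ from that corner form a closed chain. Consecutive rhombi in it share an obtuse vertex $v$, and every $v$ occurs in some chain. Expanding shows that $(a\varepsilon)_v$ is $\pm n$ times the difference of their numbers.

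Let $a^{x,s}$ be the sum, over the corners at $x$, of the function $\min(l,s)(n-\max(l,s))$ of the distance $l$ from the corner. Its rhombus numbers are $1$ on this chain and $0$ elsewhere. So the $a^{x,s}$ form a basis of $\Lambda^\circ$. Moreover, $a\varepsilon\equiv0\pmod{nN}$ means that the numbers of $a$ are constant modulo $N$ along each chain. After subtracting an element of $\Lambda^\circ$, they are all divisible by $N$.
\end{proof}

\subsection{The quantum trace map}

Let $\mathcal X$ be the quantum torus with basis $x^a$, $a\in\Lambda$, in which $x^ax^b=\bar q^{\,2\langle a,b\rangle}x^bx^a$. We use the following results of L\^e and Yu \cite[\S\S9--12]{LY}.
\begin{itemize}
\item[(T1)] There is an algebra map $\tr^X:\cS_{\bar q}(\fS)\to\mathcal X$. It is a sum, over states on the edges, of tensor products of traces of stated webs in the faces. The trace of a face is injective on its reduced stated skein algebra.
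\item[(T2)] If the states on an edge have total weight $\nu$, then every monomial in the trace has exponents $n(\nu,\varpi_1),\dots,n(\nu,\varpi_r)$ along that edge.
\item[(T3)] For a small vertex $v=(i,j,k)$ of a face, let $\mathsf g_v$ be the tripod with colors $\Lambda^iV,\Lambda^jV,\Lambda^kV$ and highest weight states. Its trace is a monomial, up to a unit. The exponents $\kappa_v$ of these monomials form a basis of the balanced lattice of the face.
\end{itemize}
These results are stated for webs of color $V$, which suffices when $[n]_q!\neq0$. They extend to all $\bar q$ by specialization. Indeed, a vertex pushed into an edge is replaced by its matrix entries, and a stated arc of color $\Lambda^kV$ is a quantum minor of stated arcs of color $V$. So the traces of all stated webs have Laurent polynomial coefficients.

Order $\Lambda$ by a translation-invariant total order which refines the sum of the coordinates on edges. Every nonzero element of $\mathcal X$ then has a leading exponent.

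\begin{lemma}\label{lead}
For every $\bar q$, the leading exponents of the traces of webs generate $\Lambda$.
\end{lemma}

\begin{proof}
Let $\bar{\mathsf g}_v$ be $\mathsf g_v$ with its orientation reversed. It has the dual colors, again with highest weight states. Its trace is nonzero, since reversal is an automorphism of the reduced skein algebra. Given $a\in\Lambda$, write $a=\sum_va_v\kappa_v$ on each face, and place there the stated web $\prod_v\mathsf g_v^{\,a_v+k}\,\bar{\mathsf g}_v^{\,k}$, with the same large $k$ for all faces.

The product $\prod_v\mathsf g_v\bar{\mathsf g}_v$ has the same self-dual multiset of colors on all three sides. The restrictions of $a$ agree across edges, and the fundamental weights are independent. So, by (T2), the colors on the two sides of each edge match. Join the legs by braids to get a closed web $w_a$. By (T2), the largest sum of edge coordinates in its state sum occurs only when all states are highest. The braids act on those states by nonzero scalars. Hence the leading exponent of $w_a$ is $a+ky$, where $y$ is independent of $a$. Now compare $w_a$ with $w_0$.
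\end{proof}

\begin{lemma}\label{growth}
For every $\bar q$, the map $\tr^X$ is injective. The rank of $\cS_{\bw}(\fS)$ over $\cF(\cS_{\be}(\fS))$ is at most $N^\delta$.
\end{lemma}

\begin{proof}
Let $F_kA$ be spanned by tensor products of coefficients of $E_{\lambda_1},\dots,E_{\lambda_m}$ with $\sum(\lambda_i,2\rho)\le k$. This is an algebra filtration by good modules, and $\cF(F_k)\subset F_{Nk}$. By (G1) and (G3), the number $\varphi(k)=\dim(F_kA)^U$ does not depend on $\bar q$. The classical case gives $\varphi(k)=O(k^\delta)$.

So $\cS_{\bar q}(\fS)$ is a domain of Gelfand--Kirillov dimension at most $\delta$, and its proper quotients have smaller dimension. The image of $\tr^X$ has dimension $\delta$ by Lemma \ref{lead}. Hence $\tr^X$ is injective.

Suppose that $s$ elements of $(F_uA)^U$ are independent over $\cF(\cS_{\be}(\fS))$. Then $s\varphi(k)\le\varphi(Nk+u)$ for all $k$. Iterating gives $s^j=O(N^{j\delta})$, so $s\le N^\delta$.
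\end{proof}

\begin{lemma}[compare \cite{Wa25}]\label{index}
The subgroup $\Lambda_{\bw}=\{a:\bw^{2\langle a,b\rangle}=1\text{ for all }b\in\Lambda\}$ has index $d^{2g}N^{\delta-pr}$ in $\Lambda$.
\end{lemma}

\begin{proof}
The degrees of the edge weights in (T2) define a cycle on the dual graph. This gives a homomorphism $h:\Lambda\to H$ which sends every exponent in the trace of a web to the class of that web. It is onto, as one sees from links at $\bar q=1$. Take $\bar q^{\,2}$ to be a primitive $n$-th root of unity, so that the Frobenius map is the identity. Leading terms in \eqref{comm} and Lemma \ref{lead} give
\[
\langle a,b\rangle\equiv\pm\, h(a)\cdot h(b)\pmod n.
\]
In particular $h(\Lambda^\circ)=0$. Testing against $b\in n\Z^{\mathcal V}$ and using Lemma \ref{rhomb} gives $\Lambda_{\bw}\subset\Lambda^\circ+N\Lambda$. Since $\bw^{2N}$ has order $d$, the congruence then gives $\Lambda_{\bw}=\Lambda^\circ+Nh^{-1}(dH)$.
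\end{proof}

\subsection{Normality}

Let $\pi:G^m\to(T/W)^p$ record the characteristic polynomials of the peripheral holonomies, and let $F$ be the function field of $(T/W)^p$.

\begin{lemma}\label{geom}
The map $\pi$ is smooth outside codimension two, and its generic fiber is geometrically integral.
\end{lemma}

\begin{proof}
Suppose that a representation fixes no nonzero element of $\mathfrak{sl}_n$. Then $H^2(\fS,\partial\fS;\mathfrak{sl}_n)=0$ by duality, so restriction to the boundary is onto on $H^1$. If the peripheral holonomies are also regular, then $\pi$ is smooth there, since $G\to T/W$ is smooth at regular elements \cite{St}.

A representation which fixes a nonzero element fixes a nilpotent one or lies in a proper Levi subgroup. These loci have codimension at least $2(m-1)\ge2$. The non-regular elements have codimension three in $G$. Each peripheral holonomy map to $G$ is smooth on the complement of the above loci: by the preceding paragraph if $p=1$, and because it is a projection if $p\ge2$. This proves the first claim.

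Let $F'$ be the algebraic closure of $F$ in $\C(G^m)$. We must show that $F'=F$. By normality, $F'$ lies in the coordinate ring of the generic fiber, so it embeds into every field over which this fiber has a point. If $g\ge1$, take companion matrices at the punctures. Every element of $\SL_n(F)$ is a commutator \cite{Th}, so there is an $F$-point. If $g=0$, then $p\ge3$. Let $F_{ij}$ be the splitting field of the $i$-th and $j$-th characteristic polynomials. Over any field, a nonscalar invertible matrix is a product of two matrices with prescribed eigenvalues in that field, subject only to the determinant condition \cite{So}. So there is an $F_{ij}$-point. The $F_{ij}$ are Galois over $F$, and $F_{12}\cap F_{13}\cap F_{23}=F$.
\end{proof}

Put $C_0=\cF(C)=\C[NP]^W$. The ring $C$ is finite and flat over $C_0$, of rank $N^r$. Through the peripheral skeins, $C^{\ot p}$ maps to the center and $C_0^{\ot p}$ maps to $Z_0$.

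\begin{theorem}\label{punct}
The center of $\cS_{\bw}(\fS)$ is $Z_1=Z_0\ot_{C_0^{\ot p}}C^{\ot p}$, which is a normal domain. The rank is $d^{2g}N^{\delta-pr}$.
\end{theorem}

\begin{proof}
Let $\mathcal Y$ be the pullback of $\pi$ along the $N$-th power map of $(T/W)^p$. It is finite and flat over $G^m$, hence Cohen--Macaulay. By Lemma \ref{geom}, it is irreducible and smooth outside codimension two. So it is normal. By Lemma \ref{twist}, $Z_1$ is the ring of invariants of $\cO(\mathcal Y)$ under $G$ and the finite group dual to $H/dH$. Thus $Z_1$ is a normal domain. It is integral over $Z_0$, so the natural map $Z_1\to Z$ is injective.

The ranks of $\cF(\cS_{\be}(\fS))$ and $Z_1$ over $Z_0$ are $d^{2g}$ and $N^{pr}$. By Lemma \ref{growth}, the skein algebra has rank at most $d^{2g}N^{\delta-pr}$ over $Z_1$.

On the other hand, the leading exponent of a central element lies in $\Lambda_{\bw}$, by Lemma \ref{lead}. The leading exponents of all elements form a monoid which generates $\Lambda$, so it maps onto the finite group $\Lambda/\Lambda_{\bw}$. Elements whose leading exponents lie in distinct classes are independent over $Z$. By Lemma \ref{index}, the rank over $Z$ is at least $d^{2g}N^{\delta-pr}$. Hence the two ranks agree, and $\Frac Z=\Frac Z_1$. Since $Z$ is integral over the normal ring $Z_1$, we get $Z=Z_1$.
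\end{proof}

\begin{corollary}\label{slice}
Let $p=1$, and let $\Omega$ be an algebraic closure of $\Frac C$. Then $\cS_{\bw}(\fS)\ot_C\Omega$ embeds in a quantum torus over $\Omega$.
\end{corollary}

\begin{proof}
First, $\tr^X(C)\subset\C[\Lambda^\circ]$. Indeed, let $\bar q$ not be a root of unity, and remove from $\tr^X(f)$ its terms in $\Lambda^\circ$. The remainder commutes with the image of $\tr^X$. If it were nonzero, its leading exponent would lie in $\Lambda^\circ$ by Lemma \ref{lead}. So it is zero, and by specialization it is zero for all $\bar q$.

Both $C$ and $\C[\Lambda^\circ]$ have dimension $r$, so we can embed $\C[\Lambda^\circ]$ in $\Omega$ over $C$. As $\Lambda^\circ$ is a summand, $\mathcal X\ot_{\C[\Lambda^\circ]}\Omega$ is a quantum torus over $\Omega$ containing $\mathcal X$. The kernel of the map from $\cS_{\bw}(\fS)\ot_C\Omega$ to it does not meet $Z\setminus0$. By Lemma \ref{geom} and Theorem \ref{punct}, $\Frac Z\ot_C\Omega$ is a field. So inverting $Z\setminus0$ embeds $\cS_{\bw}(\fS)\ot_C\Omega$ in a simple algebra, and the kernel is zero.
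\end{proof}

\section{The center and the rank for closed surfaces of genus at least two}

In this section $p=0$, $g\ge2$ and $\cS=\cS_{\bw}(\fS)$. The scheme $\fR\subset G^{2g}$ is an irreducible normal complete intersection of codimension $D$, by \cite[\S11]{Sim} and \cite{RBC}. In particular, $\cO(\fX)^{(d)}$ is a normal domain.

\subsection{Torsion-freeness}

Let $A$ be the stated skein algebra of $\fS$ minus a disc, and put $M=A/A\mu(\fm)$. The proof below adapts Donkin's method for good filtrations on complete intersections \cite{Don2}.

\begin{proposition}\label{tf}
We have $\cS=M^U$. The Frobenius map identifies $\cO(\fX)^{(d)}$ with $Z_0$, and $\cS$ is torsion-free over $Z_0$.
\end{proposition}

\begin{proof}
{\bf Step 1: a graded cover of $B$.} Let $B^+=\bigoplus_kB_k^+\subset B[t]$, where $B^+_k$ is $t^k$ times the space of coefficients of $V^{\ot k}$. This is $\cO_\omega(M_n)$ with its product twisted by the braiding. Each $B_k^+$ is good \cite{Don}, and $B^+/(t^n-1)=B$. Let $\C_0=B^+/B^+_{>0}$. The twist comes from a monoidal functor, so it does not change the bar complex computing $\Tor^{B^+}(\C_0,\C_0)$. The algebra $\cO_\omega(M_n)$ is an iterated skew polynomial ring in $n^2$ variables. Hence this Tor is finite-dimensional, and vanishes in homological degrees above $n^2$.

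Let $\C_\epsilon$ be the $B^+$-module given by the counit and $t=1$. Its associated graded module is $\C_0$. So it has a resolution $F_\bullet$ of length $n^2$ by free modules of finite rank.

{\bf Step 2: depth.} Put $A^+=A\ot\C[t]_{(t-1)}$ and $\cO^+=\cO_0\ot\C[t]_{(t-1)}$. Then $\mu$ extends to $B^+\to A^+$. The central element $t^n-1$ is regular in both rings, so
\[
\Tor_i^{B^+}(A^+,\C_\epsilon)=\Tor_i^B(A,\C_\epsilon).
\]
The Frobenius image of $\fm_{\be}$ is central in $B$, has central image in $A$, and kills $\C_\epsilon$. So these groups are killed by the ideal $\mathfrak a\subset\cO^+$ generated by $t-1$ and $\mu\cF(\fm_{\be})$. By Lemma \ref{twist}, $\cO^+/\mathfrak a$ is the degree zero part $\cO(\fR)_0$ of $\cO(\fR)$. Thus $\mathfrak a$ is prime, of height $D+1=n^2$.

By Proposition \ref{fin}, $A^+\ot_{B^+}F_\bullet$ is a complex of length $n^2$ of finite projective modules over the regular ring $\cO^+$. Its homology is supported in codimension at least $n^2$. By the acyclicity lemma \cite{PS}, it is a resolution of $M$. By the Auslander--Buchsbaum formula, every associated prime of $M$ has height at most $n^2$, and so equals $\mathfrak a$. Thus $M$ is torsion-free over $\cO(\fR)_0$.

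{\bf Step 3: invariants.} By Step 2, the bar complex with terms $A^+\ot(B^+/\C)^{\ot j}$ computing $\Tor^{B^+}(A^+,\C_\epsilon)$ is a resolution of $M$ by good modules. Filter it by the total degree $w$ of the factors $B^+/\C$. The $w$-th layer is $A^+$ tensored with the degree $w$ part of the bar complex of $\C_0$. By Step 1, it is exact for large $w$. So for large $w$, the subcomplex of filtration at most $w$ is a {\em finite} resolution of $M$ by good modules.

By (G1) and induction from its left end, this resolution stays exact on taking invariants. Setting $t=1$, we find that $M^U$ is the cokernel of $(A\ot\fm)^U\to A^U$. This is $\cS$, by Proposition \ref{inv}.

Therefore $\cS$ is torsion-free over $\cO(\fX)_0$. It is nonzero, because evaluation in $\mathbb R^3$ sends the empty web to $1$. Every nonzero element of the domain $\cO(\fX)^{(d)}$ divides a nonzero element of $\cO(\fX)_0$, so it acts injectively too.
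\end{proof}

\subsection{The grading along a separating curve}

Choose an oriented curve $c$ which separates $\fS$ into surfaces $\fS_1,\fS_2$ of positive genera $g_1,g_2$. It gives a map $C\to\cS$ which sends $C_0$ into $Z_0$. Put $L_0=\Frac\C[NP]$. Then $C\ot_{C_0}L_0=L$, and $L/L_0$ is Galois with group $Q/NQ$, where $\nu$ acts by $\tau_{2\nu}$. Define
\[
\widetilde\cS=\cS\ot_{C_0}L_0=\cS\ot_CL,\qquad
\cS'=(\cS_{\bw}(\fS_1)\ot_CL)\ot_L(\cS_{\bw}(\fS_2)\ot_CL).
\]

\begin{proposition}\label{grad}
The ring $\widetilde\cS$ has a grading by $Q$ with the following properties.
\begin{enumerate}
\item[(a)] The component $\widetilde\cS_0$ is the image of $\cS'$.
\item[(b)] We have $fx=x\,\tau_{2\nu}(f)$ for $f\in L$ and $x\in\widetilde\cS_\nu$.
\item[(c)] If a web crosses $c$ in the object $Y$, the degrees of its components are weights of $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
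By Lemma \ref{ann}, the projections onto weight spaces define orthogonal idempotents $\mathsf e_\nu\in\cA(Y,Y)\ot_CL$, natural in $Y$. Insert $\mathsf e_\nu$ into a web along a collar of $c$. By naturality this is a well-defined operator on $\widetilde\cS$, and we obtain a decomposition satisfying (c). Since $c$ separates, $Y$ has degree zero, so $\nu\in Q$. By Lemma \ref{ann}, $\mathsf e_0$ factors through copies of the empty object, which gives (a). Comparing loops over and under $Y$ gives (b) for $f\in C$, and $L_0$ is central.

It remains to check multiplicativity. Let $\phi\boxtimes\phi'$ be the result of stacking $\phi\in\cA(Y,Y)$ above $\phi'\in\cA(Y',Y')$. For objects of degree zero, this operation is $C_0$-bilinear. In $\phi\boxtimes1$ the winding strands pass over $Y'$, and in $1\boxtimes\phi'$ they pass under $Y$. By (R), in both cases the weight of $Y'$ can only decrease. So $\chi'(\phi\boxtimes\phi')$ is triangular, with diagonal block
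\[
\tau_{2\nu'}\chi'(\phi)\ot\chi'(\phi')\quad\text{on }Y_\nu\ot Y'_{\nu'}.
\]
As $\tau_{2\nu'}$ fixes $L_0$, this persists after tensoring with $L_0$. Thus the idempotent $\mathsf e_\nu\boxtimes\mathsf e_{\nu'}$ is strictly triangular, hence zero, on every weight space of $Y\ot Y'$ other than that of weight $\nu+\nu'$.
\end{proof}

We next examine the classical ring $\widetilde Z_0=Z_0\ot_{C_0}L_0$. Put
\[
Z'=Z_0(\fS_1)\ot_{C_0}Z_0(\fS_2)\ot_{C_0}L_0.
\]
Choose standard generators $a\in\pi_1\fS_1$ and $b\in\pi_1\fS_2$, based on $c$, such that $ab$ is represented by a simple curve $\gamma$ meeting $c$ twice. Color $\gamma$ by $V$.

\begin{lemma}\label{class}
The ring $\widetilde Z_0$ is a domain containing $Z'$. With $\Bbbk=\Frac Z'$, the ring $\widetilde Z_0\ot_{Z'}\Bbbk$ is a group algebra $\Bbbk[t^\nu:\nu\in Q]$. In $\widetilde\cS\ot_{Z'}\Bbbk$ we have
\[
\cF(\gamma)=u_0+\sum_{\alpha\text{ a root}}u_\alpha t^\alpha,
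\]
where $u_0$ and the $u_\alpha$ have degree zero, and the $u_\alpha$ are invertible.
\end{lemma}

\begin{proof}
Let $\fR_i$ be the variety over $\C(T)$ of representations of $\pi_1\fS_i$ which send $c$ to the generic point of $T$. The generic fiber of $\pi$ for $\fS_i$ becomes $G\times^T\fR_i$ over $\C(T)$. By Lemma \ref{geom}, $\fR_i$ is geometrically integral. Hence
\[
\cO(\fX)\ot_C\C(T)=\cO(\fR_1\times\fR_2)^T
\]
is a domain, and $\widetilde Z_0$ is its $(d)$-part. Conjugating the second factor alone by $T$ gives a classical $Q$-grading, compatible with the grading by $H$. The classical degree zero part of $\widetilde Z_0$ is $Z'$.

Write $a_{ij}$ and $b_{ij}$ for the matrix entries of $a$ and $b$. The trace of $\gamma$ is $\sum a_{ij}b_{ji}$. For $i\ne j$, the term $a_{ij}b_{ji}$ has classical degree a root, and each root occurs once. These terms are nonzero. Otherwise, by symmetry under $W$, the holonomy of $a$, say, would be diagonal. It would then commute with that of $c$ for all representations of the free group $\pi_1\fS_1$, which is false.

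Put $t_\alpha=a_{ij}b_{ji}/(\tr a\,\tr b)$. It lies in $\widetilde Z_0\ot\Bbbk$, and is invertible because $t_\alpha t_{-\alpha}\in\Bbbk^\times$. Let $t^\nu$ be the monomials in the $t_\alpha$ with $\alpha$ simple. They form a basis over $\Bbbk$. Each $u_\alpha$ is the Frobenius image of $\tr a\,\tr b$, times an element of $\Bbbk^\times$. It is invertible because its $n$-th power lies in $\Bbbk^\times$. All the $u$'s come from $\fS_1\sqcup\fS_2$, so they have degree zero.
\end{proof}

We do not assume any relation between this classical grading and the grading of Proposition \ref{grad}.

\subsection{The center and the rank}

\begin{theorem}\label{closed}
The algebra $\cS$ is a domain, its center is $Z_0$, and its rank is $d^{2g}N^{(2g-2)D}$.
\end{theorem}

\begin{proof}
Put $\cG=\widetilde\cS\ot_{Z'}\Bbbk$. By Propositions \ref{fin} and \ref{tf}, it contains $\cS$, and is finite and torsion-free over $\Bbbk[t^\nu]$.

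{\bf Step 1: degree zero.} By Corollary \ref{slice}, $\cS'$ embeds in a tensor product of two quantum tori over $\Omega$. So it is a domain. By Theorem \ref{punct}, its center is $Z'\ot_{L_0}L$, and its rank is $d^{2g}N^{(2g-2)D-2r}$. Hence $\cS'\ot_{Z'}\Bbbk$ is a division algebra, and its nonzero quotient $\cG_0$ equals it. The center of $\cG_0$ is $\Bbbk\ot_{L_0}L$, and
\begin{equation}\label{dim0}
\dim_\Bbbk\cG_0=d^{2g}N^{(2g-2)D-r}.
\end{equation}

{\bf Step 2: the degrees of the $t^\nu$.} Since $\cG_0$ is a division ring, the homogeneous non-units span a graded ideal $J$. In $\cG/J$ every nonzero homogeneous element is a unit. As $Q$ is orderable, $\cG/J$ is a domain whose units are homogeneous. Let $\psi(\nu)$ be the degree of $t^\nu$ in $\cG/J$. Since $t^\nu$ commutes with $L$, Proposition \ref{grad}(b) gives $\psi(\nu)\in NQ$.

The homomorphism $\psi$ is injective. To see this, choose a minimal prime $\mathfrak p$ of the center of $\cG$ with $\mathfrak p\cap\Bbbk[t^\nu]=0$. It is graded, so it lies in $J$. Modulo $\mathfrak p$, the unit $t^\nu$ is homogeneous, necessarily of degree $\psi(\nu)$. If this degree is zero, then $t^\nu$ is algebraic over $\Bbbk$ by \eqref{dim0}. This forces $\nu=0$.

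{\bf Step 3: a unit in every degree.} Let $\gamma_k$ be $\gamma$ colored by $\Lambda^kV$, with $\gamma_n=1$. By threading, $\cF(\gamma)$ is a combination of monomials $\gamma_{k_1}\cdots\gamma_{k_s}$ with $\sum k_i=N$, in which $\gamma_1^N$ has coefficient $1$. View $Q$ inside $\Z^n$. By Proposition \ref{grad}(c), each component of $\gamma_k$ has a degree with entries in $\{0,\pm1\}$ and $\ell^1$-norm at most $2k$. This has two consequences.
\begin{enumerate}
\item[(i)] All components of $\cF(\gamma)$ have degrees of $\ell^1$-norm at most $2N$.
\item[(ii)] For a root $\beta$, the component of $\cF(\gamma)$ of degree $N\beta$ is $((\gamma_1)_\beta)^N$.
\end{enumerate}
By Lemma \ref{class} and Step 2, $\cF(\gamma)$ has a nonzero component modulo $J$ in degree $\psi(\alpha)$, for each root $\alpha$. By (i), the nonzero element $\psi(\alpha)/N$ of $Q$ is a root. So $\psi/N$ permutes the roots, and $\psi(Q)=NQ$. By (ii), $(\gamma_1)_\beta\notin J$ for every root $\beta$. Thus every $\cG_\nu$ contains a unit. It follows that $J=0$ and that each $\cG_\nu$ has dimension one over $\cG_0$. In particular, $\cG$ and $\cS$ are domains.

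{\bf Step 4: the center.} The center of $\cG$ is graded. A homogeneous central element commutes with $L$, so its degree lies in $NQ$. After division by some $t^\nu$, it lies in the center $\Bbbk\ot_{L_0}L$ of $\cG_0$. It commutes with the units of all degrees, so it is invariant under ${\rm Gal}(L/L_0)$ and lies in $\Bbbk$. Hence the center of $\cG$ is $\Bbbk[t^\nu]$. The rank of $\cG$ over it is $N^r\dim_\Bbbk\cG_0=d^{2g}N^{(2g-2)D}$.

So $\cS\ot_{Z_0}\Frac Z_0$ becomes a central algebra of this dimension over the extension field $\Frac\widetilde Z_0$. It is therefore central, of the same dimension, over $\Frac Z_0$. The center of $\cS$ lies in $\Frac Z_0$ and is integral over the normal ring $Z_0$, so it equals $Z_0$.
\end{proof}

\section{The center and the rank for the torus}

Let $\mathbb T_{\bar q}$ be the quantum torus with basis $e^{(a,b)}$, for $a,b\in P$, and product
\[
e^{(a,b)}e^{(a',b')}=q^{(a,b')-(a',b)}e^{(a+a',b+b')}.
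\]
We show that the skein algebra of the closed torus is $\mathbb T_{\bar q}^W$ for every $\bar q$. This is known for $n=2$ \cite{FG} and for generic $\bar q$ \cite{GJV}.

\subsection{Highest weight endomorphisms in the annulus}

Let $\chi_\lambda:\cA(E_\lambda,E_\lambda)\to\C[P]$ be the algebra map given by the action of $\chi$ on the highest weight line. Let $W_\lambda$ be the stabilizer of $\lambda$.

\begin{lemma}\label{cell}
The image of $\chi_\lambda$ lies in $\C[P]^{W_\lambda}$. Its kernel is spanned by morphisms which factor through some $E_\mu$ with $\mu\prec\lambda$.
\end{lemma}

\begin{proof}
For $\phi:E\ot E_\lambda\to E_\lambda\ot E$, the map $(v_\lambda^*\ot1)\phi(-\ot v_\lambda)$ commutes with the Levi subalgebra of $\lambda$. So its traces on the weight spaces of $E$ are $W_\lambda$-invariant. This proves the first claim.

For the second we use affine skew Howe duality, as in \cite{Qu}. List the colors of $E_\lambda$ in decreasing order, and pad the list with many $n$'s in front and many $0$'s at the end. This gives $\mathbf k\in\Z^s$ with $s\ge3$. Let $\dot U$ be Lusztig's modified form at $q$ of the quantum loop algebra of $\mathfrak{sl}_s$. We use its idempotents $1_{\mathbf l}$, for $\mathbf l\in\Z^s$ with the same sum as $\mathbf k$. Grade it by giving the affine generators $E_0,F_0$ degrees $1,-1$ and the other generators degree $0$.

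Send $\mathbf l$ to $\bigotimes_i\Lambda^{l_i}V$, arranged around the annulus, and the divided powers of the Chevalley generators to ladder rungs. For generic $q$ this is a functor $\Psi$ to $\cA$, because each defining relation involves at most two gaps, and so is a planar relation of \cite{CKM}. The functor exists for all $q$, since relations can be tested by the faithful functor $\chi$, whose matrix entries are Laurent polynomials in $\bar q$.

Planar morphisms between these objects are ladders, for every $q$ \cite{CKM,El}. Given $\phi:E\ot E_\lambda\to E_\lambda\ot E$, split some strands of color $n$ to create $E^*\ot E$, apply $\phi$, carry $E$ through the affine gap, and merge again. Thus any finite set of endomorphisms of $E_\lambda$ lies in $\Psi(1_{\mathbf k}\dot U1_{\mathbf k})$ once the padding is large. Carrying a strand of color $n$ around the annulus gives an element $u$ of degree $n$ with $\Psi(u)=1$.

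Let $I$ be the ideal generated by the $1_{\mathbf l}$ such that the decreasing rearrangement of $\mathbf l$ strictly dominates $\mathbf k$. The corresponding objects are zero or have highest weight $\prec\lambda$. Put $R=1_{\mathbf k}(\dot U/I)1_{\mathbf k}$ and $m_i=k_i-k_{i+1}$, so that $\sum m_i=n$. We claim that $R$ is a quotient of
\[
R'=\textstyle\bigotimes_i\C[\cP_{i,1},\dots,\cP_{i,m_i},\cP_{i,m_i}^{-1}].
\]
We use two results of Chari and Pressley \cite[\S\S5--6]{CP}. First, the integral form has a triangular decomposition. Its outer parts are generated by the divided powers of the Drinfeld generators $x^\pm_{i,a}$. Its middle part is commutative, and is generated by the Cartan part and elements $\cP_{i,j}$, $j\in\Z$, with $\cP_{i,0}=1$. Second, if a weight vector $v$ is killed by the positive part, then
\[
(x^+_{i,a})^{(j)}(x^-_{i,b})^{(j)}v\doteq\cP_{i,\pm j}v\qquad\text{whenever }a+b=\pm1,
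\]
where $\doteq$ means equality up to a nonzero scalar.

Take $v=1_{\mathbf k}\in\dot U/I$. The first result shows that the $\cP_{i,j}$ generate $R$. Fix $i$, drop it from the notation, and write $m=m_i$. Then $\cP_{\pm j}v=0$ for $j>m$, since the weight $\mathbf k-j\alpha_i$ belongs to $I$. The pairs $(x^+_a,x^-_{-a})$ satisfy the $\mathfrak{sl}_2$ relations, and $x_0^+$ and $x_1^+$ commute up to $q^{\pm2}$. So for $0\le j\le m$,
\begin{align*}
\cP_{-j}v&\doteq(x_0^+)^{(j)}(x_{-1}^-)^{(j)}v=(x_0^+)^{(j)}(x_1^+)^{(m-j)}(x_{-1}^-)^{(m)}v\\
&\doteq(x_1^+)^{(m-j)}(x_0^+)^{(j)}(x_{-1}^-)^{(m)}v\\
&=(x_1^+)^{(m-j)}(x_0^-)^{(m-j)}(x_0^+)^{(m)}(x_{-1}^-)^{(m)}v\doteq\cP_{m-j}\cP_{-m}v.
\end{align*}
The case $j=0$ shows that $\cP_m$ is invertible, and the claim follows.

Map $R$ to $\C[P][t^{\pm1}]$ by $y\mapsto\chi_\lambda\Psi(y)\,t^{\deg y}$. The image contains $t^n$ and, up to powers of $t$, the $r$ algebraically independent images of the core loops. So it has transcendence degree $n$, as does the domain $R'$. Hence the map is injective. Now let $\chi_\lambda(x)=0$. We may assume that $x$ is homogeneous for the winding degree in $\Z/n$. Using $u$, write $x=\Psi(y)$ with $y$ homogeneous. Then $y\in I$.
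\end{proof}

\subsection{The skein algebra of the torus}

Cutting the torus into an annulus identifies its skein algebra with $\bigoplus_Y\cA(Y,Y)$ modulo commutators. Define $\Tr(x)\in\mathbb T_{\bar q}$ by taking the trace of $\chi(x)$ on each $Y_\nu$, replacing $e^\mu$ by $e^{(\mu,\nu)}$, and summing over $\nu$.

\begin{theorem}\label{torus}
Let $\fS$ be the closed torus. For every $\bar q$, the map $\Tr$ is an algebra isomorphism $\cS_{\bar q}(\fS)\to\mathbb T_{\bar q}^W$. At $\bw$, the center is $Z_0$ and the rank is $d^2N^{2r}$.
\end{theorem}

\begin{proof}
Each web is a coupon with one horizontal and one vertical loop. Stacking two such webs creates two crossings, of opposite signs. By (R), the upper web gains a nonnegative weight at each of them. Its coupon preserves weight and its loops close up, so both gains are zero. The remaining scalar is the one defining $\mathbb T_{\bar q}$, for a suitable orientation. Hence $\Tr$ is multiplicative.

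Let $\cS_{\preceq\lambda}$ be spanned by the endomorphisms of the $E_\mu$ with $\mu\preceq\lambda$. Lemma \ref{cell} and the commutator relation give:
\begin{equation}\label{drop}
\text{if }x\in\cS_{\preceq\lambda}\text{ and }\Tr(x)\text{ has no term }e^{(\mu,\lambda)},\text{ then }x\in\cS_{\prec\lambda}.
\end{equation}
So $\Tr$ is injective.

Let $\epsilon_1,\dots,\epsilon_n$ be the weights of $V$. A simple curve of class $(i,j)$ with $i,j\ge0$, colored by $E$, is the closure of the identity of $E^{\ot(i+j)}$. Its trace is $\sum_\nu\dim E_\nu\,e^{(i\nu,j\nu)}$. Threading by power sums, we see that the image contains $p_v=\sum_ke^{v\ot\epsilon_k}$ for all $v\in\Z_{\ge0}^2$. Every $W$-orbit in $P^2$ contains an element $\sum_kv_k\ot\epsilon_k$ with $v_k\in\Z_{\ge0}^2$. The product of the $p_{v_k}$ with $v_k\ne0$ is a nonzero multiple of its orbit sum, plus orbit sums with fewer nonzero $v_k$. So the $p_v$ generate $\mathbb T_{\bar q}^W$, and the image contains $\mathbb T_{\bar q}^W$.

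Conversely, let $x\in\cS_{\preceq\lambda}$. The part of $\Tr(x)$ with $\nu=\lambda$ is $W_\lambda$-invariant, by Lemma \ref{cell}. Its sum over $W/W_\lambda$ is $\Tr(x')$ for some $x'$, and $x'\in\cS_{\preceq\lambda}$ by \eqref{drop}. Then $x-x'\in\cS_{\prec\lambda}$. By induction, $\Tr(x)$ is $W$-invariant.

Checking on the above generators, $\cF$ is the restriction of $e^{(a,b)}\mapsto e^{(Na,Nb)}$. The center $\mathcal Z$ of $\mathbb T_{\bw}$ is spanned by the $e^{(Na,Nb)}$ with $d$ dividing the degrees of $a$ and $b$. So $\mathcal Z^W=Z_0$, and $\mathbb T_{\bw}$ has rank $d^2N^{2r}$ over $\mathcal Z$. The group $W$ acts faithfully on $\mathcal Z$. By Galois descent, $\mathbb T_{\bw}^W$ has center $\mathcal Z^W$ and the same rank.
\end{proof}

\section{The Unicity Theorem and the Bonahon--Higgins conjecture}

\begin{proof}[Proof of Theorems \ref{main1}--\ref{main4}]
The skein algebra is $\C$ for the sphere and the disc, and $C$ for the annulus. In all other cases, the domain property, the center, its normality and the rank are given by Proposition \ref{inv} and Theorems \ref{punct}, \ref{closed} and \ref{torus}. Proposition \ref{fin} gives the finiteness statements. Applied to $\be$, this shows that $\cS_{\be}(\fS)$ is a domain, finite over its central subalgebra $\cS_{\be}(\fS)^{(d)}$. Every nonzero ideal meets this subalgebra, on which $\cF$ is injective. So $\cF$ is injective. Finally, the conclusions of Theorem \ref{main2} hold for every affine almost Azumaya algebra \cite{FKL1}.
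\end{proof}

\begin{proof}[Proof of Corollary \ref{main5}]
Let $Z_{\rm BH}$ be generated by the peripheral skeins and the links threaded by the polynomials $e_k(z^{N'})$. Under Lemma \ref{twist}, these links are, up to scalars, the Frobenius images of products of the functions $\sigma\mapsto e_k(\sigma(\gamma)^d)$ on $\fX$, where $\gamma\in\pi_1\fS$. If $d=1$, these functions generate $\cO(\fX)$, so $Z_{\rm BH}=Z$ by Theorem \ref{main3}.

Suppose that $d>1$, $n\ge3$ and $g\ge1$. Let $\xi$ be a character of $\pi_1\overline\fS$ of order $d$, and put $\sigma=\xi\oplus\xi^{-1}\oplus1^{n-2}$. The representation $\sigma$ and the trivial one have the same peripheral holonomy, and the above functions agree on them. By Theorems \ref{punct}, \ref{closed} and \ref{torus}, they define two characters of $Z$ which agree on $Z_{\rm BH}$. Choose $\gamma$ with $\xi(\gamma)=e^{2\pi i/d}$. The function $\tr(\gamma)\tr(\gamma^{-1})$ lies in $\cO(\fX)^{(d)}$, and takes the distinct values $(n-2+2\cos(2\pi/d))^2$ and $n^2$ at these two characters. So $Z_{\rm BH}\ne Z$.
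\end{proof}

\begin{remark}
The theorems extend to disconnected surfaces, and the ranks multiply. Indeed, each skein algebra above is obtained from a field extension of $\C$ by forming crossed products with lattices, central localizations and subalgebras. So its tensor product over $\C$ with any domain is again a domain.
\end{remark}

\begin{thebibliography}{GuJS}
\small
\bibitem[BFR]{BFR} S. Baseilhac, M. Faitg, P. Roche, \emph{On the structure and representations of quantum graph algebras at roots of unity}, arXiv:2601.08789.
\bibitem[BBJ]{BBJ} D. Ben-Zvi, A. Brochier, D. Jordan, \emph{Integrating quantum groups over surfaces}, J. Topol. 11 (2018).
\bibitem[BH]{BH} F. Bonahon, V. Higgins, \emph{Central elements in the $\SL_d$-skein algebra of a surface}, Math. Z. 308 (2024).
\bibitem[CKM]{CKM} S. Cautis, J. Kamnitzer, S. Morrison, \emph{Webs and quantum skew Howe duality}, Math. Ann. 360 (2014).
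\bibitem[CP]{CP} V. Chari, A. Pressley, \emph{Quantum affine algebras at roots of unity}, Represent. Theory 1 (1997).
\bibitem[Co]{Co} J. Cooke, \emph{Excision of skein categories and factorisation homology}, Adv. Math. 414 (2023).
\bibitem[De]{De} P. Deligne, \emph{Cat\'egories tannakiennes}, The Grothendieck Festschrift II, Birkh\"auser, 1990.
\bibitem[Do1]{Don2} S. Donkin, \emph{The normality of closures of conjugacy classes of matrices}, Invent. Math. 101 (1990).
\bibitem[Do2]{Don} S. Donkin, \emph{The $q$-Schur algebra}, Cambridge University Press, 1998.
\bibitem[El]{El} B. Elias, \emph{Light ladders and clasp conjectures}, arXiv:1510.06840.
\bibitem[EK]{EK} P. Etingof, A. Kirillov Jr., \emph{Macdonald's polynomials and representations of quantum groups}, Math. Res. Lett. 1 (1994).
\bibitem[FG]{FG} C. Frohman, R. Gelca, \emph{Skein modules and the noncommutative torus}, Trans. Amer. Math. Soc. 352 (2000).
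\bibitem[FKL1]{FKL1} C. Frohman, J. Kania-Bartoszynska, T. L\^e, \emph{Unicity for representations of the Kauffman bracket skein algebra}, Invent. Math. 215 (2019).
\bibitem[FKL2]{FKL2} C. Frohman, J. Kania-Bartoszynska, T. L\^e, \emph{Dimension and trace of the Kauffman bracket skein algebra}, Trans. Amer. Math. Soc. Ser. B 8 (2021).
\bibitem[GaJS]{GaJS} I. Ganev, D. Jordan, P. Safronov, \emph{The quantum Frobenius for character varieties and multiplicative quiver varieties}, J. Eur. Math. Soc., published online 2024.
\bibitem[GuJS]{GuJS} S. Gunningham, D. Jordan, P. Safronov, \emph{The finiteness conjecture for skein modules}, Invent. Math. 232 (2023).
\bibitem[GJV]{GJV} S. Gunningham, D. Jordan, M. Vazirani, \emph{Skeins on tori}, preprint, 2024.
\bibitem[KaW]{KaW} H. Karuo, Z. Wang, \emph{Center of stated ${\rm SL}(n)$-skein algebras}, arXiv:2408.12520 and arXiv:2509.18950.
\bibitem[KLW]{KLW} H. K. Kim, T. L\^e, Z. Wang, \emph{Frobenius homomorphisms for stated $\SL_n$-skein modules}, arXiv:2504.08657.
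\bibitem[KW]{KW} H. K. Kim, Z. Wang, \emph{The Unicity Theorem and the center of the $\SL_3$-skein algebra}, arXiv:2407.16812.
\bibitem[LS]{LS} T. L\^e, A. Sikora, \emph{Stated ${\rm SL}(n)$-skein modules and algebras}, arXiv:2201.00045.
\bibitem[LY]{LY} T. L\^e, T. Yu, \emph{Quantum traces for $\SL_n$-skein algebras}, arXiv:2303.08082.
\bibitem[Ma]{Ma} J. March\'e, \emph{The Kauffman skein algebra of a surface at $\sqrt{-1}$}, Math. Ann. 351 (2011).
\bibitem[PS]{PS} C. Peskine, L. Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES 42 (1973).
\bibitem[Qu]{Qu} H. Queffelec, \emph{Skein modules from skew Howe duality and affine extensions}, SIGMA 11 (2015).
\bibitem[RBC]{RBC} A. Rapinchuk, V. Benyash-Krivetz, V. Chernousov, \emph{Representation varieties of the fundamental groups of compact orientable surfaces}, Israel J. Math. 93 (1996).
\bibitem[Sik]{Sik} A. Sikora, \emph{Skein theory for $SU(n)$-quantum invariants}, Algebr. Geom. Topol. 5 (2005).
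\bibitem[Sim]{Sim} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES 80 (1994).
\bibitem[So]{So} A. Sourour, \emph{A factorization theorem for matrices}, Linear Multilinear Algebra 19 (1986).
\bibitem[St]{St} R. Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965).
\bibitem[SW]{SW} Z. Sun, Z. Wang, \emph{Coordinates for $\SL_3$-web basis elements in closed surfaces}, arXiv:2602.19445.
\bibitem[Th]{Th} R. C. Thompson, \emph{Commutators in the special and general linear groups}, Trans. Amer. Math. Soc. 101 (1961).
\bibitem[Wa1]{Wa24} Z. Wang, \emph{Stated $\SL_n$-skein modules, roots of unity, and TQFT}, arXiv:2401.09995.
\bibitem[Wa2]{Wa25} Z. Wang, \emph{Centers and representations of $\SL_n$ quantum Teichm\"uller spaces}, arXiv:2508.19727.
\end{thebibliography}

\end{document}
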